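\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim}{Claim}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\AH}{\mathrm{AH}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title{Universality of the Bers compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

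\begin{document}

\maketitle

\begin{abstract}
We prove that in any Bers compactification of complex dimension $\xi\geq 2$, every polynomially convex compact subset of $\CC^m$, $m\leq \xi/2$, is approximated by local pieces that accumulate at a boundary point. It follows that every finite complex of dimension at most $\xi/2-1$ is a retract of all small neighborhoods of some boundary point. In particular, in genus at least three every finitely presented group occurs in the local topology of every Bers compactification. The simplest case of the theorem is Bromberg's conjecture that these spaces are never locally connected. There are similar applications to deformation spaces of acylindrical $3$--manifolds.
\end{abstract}

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $p$ punctures, and put $\xi=3g-3+p$. For $Y$ in the Teichm\"uller space $\T(\bar S)$, the Bers slice $B_Y$ consists of the quasi-Fuchsian representations of $\pi_1S$ with bottom conformal boundary $Y$. It is a copy of $\T(S)$ and a bounded domain in $\CC^\xi$. Its closure $\overline{B_Y}$, the \textbf{Bers compactification}, lies in the space $\AH(S)$ of Kleinian surface groups. By a \textbf{piece} of a space we mean a subset that is both open and closed. We write $D$ for the open unit polydisk in $\CC^{\xi-m}$.

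\begin{theorem}\label{main}
Let $1\leq m\leq \xi/2$, let $K\subset\CC^m$ be a nonempty polynomially convex compact set, and let $O$ be a neighborhood of $K$. For every $Y$ there is a dense set of points $\rho\in\partial B_Y$ with the following property. Some open neighborhood $U$ of $\rho$ in $\overline{B_Y}$ has disjoint pieces $U_1,U_2,\dots$, with embeddings $\chi_k:U_k\to\CC^m\times D$, such that
\[ K\times D\ \subset\ \chi_k(U_k\cap B_Y)\ \subset\ \chi_k(U_k)\ \subset\ O\times D \]
and the sets $\chi_k^{-1}(K\times\{0\})$ converge to $\rho$.
\end{theorem}

The maps $\chi_k$ are holomorphic functions of traces. For $m=1$ the set $K$ can be any plane compactum with connected complement. The situation for $\xi=1$ is entirely different: by Minsky's theorem \cite{minsky}, $\overline{B_Y}$ is then a closed disk.

To put the theorem in context, consider first the set $\partial_0B_Y$ of boundary groups without accidental parabolics. Leininger and Schleimer \cite{LS} showed that it is homeomorphic to the space of ending laminations, and that it is connected for most surfaces. Gabai \cite{gabai} showed that it is $(\xi-2)$--connected and locally $(\xi-2)$--connected. Brock, Bromberg, Canary and Minsky \cite{BBCM} proved, for closed $S$, that $\overline{B_Y}$ is locally connected at these groups and at maximal cusps.

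At other cusps less was known. Bromberg \cite{bromberg} and Magid \cite{magid} proved that $\AH(S)$ is not locally connected when $S$ is a punctured torus or is closed. Their examples rely on a wrapping phenomenon that does not occur in Bers slices. Bromberg conjectured that $\overline{B_Y}$ nevertheless fails to be locally connected whenever $\xi\geq2$; see \cite[Conjecture 5.2]{bromberg} and \cite{canary}. Taking $K$ to be a point proves this.

\begin{corollary}\label{notlc}
If $\xi\geq2$, then $\overline{B_Y}$ and $\partial B_Y$ fail to be locally connected at a dense set of points of $\partial B_Y$, and $B_Y$ self-bumps at these points. In particular $\overline{B_Y}$ is not a ball and $\partial B_Y$ is not a sphere.
\end{corollary}

Other choices of $K$ show that the failure is not confined to connectivity. Say that a space $Z$ \textbf{repeats} a complex $L$ at $\rho$ if every sufficiently small neighborhood of $\rho$ in $Z$ retracts, for every $N\geq1$, onto an embedded union of $N$ disjoint copies of $L$.

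\begin{corollary}\label{retracts}
Let $L$ be a nonempty finite simplicial complex of dimension at most $\xi/2-1$. Then $\overline{B_Y}$ and $\AH(S)$ both repeat $L$ at a dense set of points of $\partial B_Y$.
\end{corollary}

Note that the surface is fixed while $L$ varies. Applying this to presentation complexes, we obtain the following.

\begin{corollary}\label{groups}
Suppose $\xi\geq6$, for instance that $S$ has genus at least three. For every $Y$ and every finitely presented group $G$ there is a point of $\overline{B_Y}$ each of whose small neighborhoods has a path component whose fundamental group retracts onto $G$.
\end{corollary}

The argument is not special to surface groups.

\begin{theorem}\label{acyl}
Let $M$ be a compact oriented hyperbolizable acylindrical $3$--manifold with a boundary component of genus $g\geq2$. Then $\AH(M)$ repeats every nonempty finite simplicial complex of dimension at most $(3g-5)/2$ at some point.
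\end{theorem}

\begin{remark}
The set $\overline{B_Y}$ is polynomially convex \cite{DD}, which explains the hypothesis on $K$. It also shows that no complex with cohomology in a degree $\geq\xi$ is repeated in $\overline{B_Y}$. So the dimension bound in Corollary \ref{retracts} is correct up to a factor of about two. We do not know the optimal bound. We also do not determine the pieces $U_k$ up to homeomorphism, and we prove nothing new about the space of ending laminations itself.
\end{remark}

\subsection{Plan of the paper}

Near a maximal cusp, a Bers slice magnifies to the Maskit embedding of $\T(S)$ in $\CC^\xi$. This goes back to the analysis of iterated Dehn twists by Kerckhoff and Thurston \cite{KT}. Section \ref{S:magnify} proves the version we need. If a coordinate slice of the Maskit embedding contains an isolated bounded island, then Dehn twisting produces infinitely many copies of the island accumulating at a cusp. This mechanism is Bromberg's \cite{bromberg}. Our task is to find islands, and to give them arbitrary shapes.

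The Maskit embedding has maximal cusps of its own, and it magnifies there to another Maskit embedding. In Section \ref{S:realize} we follow a coordinate slice through repeated magnifications. Each coordinate can be stretched independently, by a real factor of either sign. Combined with the derivatives of a few explicit trace polynomials, these stretches generate $\SL_\xi(\CC)$, so the slice can be turned in any direction. Making it tangent to a cusp locus and stretching anisotropically then bends it into a parabola. By iteration it approximates the graph of any entire function. This step is modeled on the generation of automorphisms by shears, due to Anders\'en and Lempert \cite{AL}, and on the use of tangencies to produce universal dynamics, as in Turaev's work \cite{turaev}.

In Section \ref{S:main} we cut out the islands using Bishop's special analytic polyhedra and prove Theorem \ref{main} and its corollaries. Section \ref{S:acyl} treats acylindrical manifolds.

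\section{Preliminaries}

This section fixes notation and collects the known results we use. Curves are simple, essential and nonperipheral, and we use the same letter for a curve and for an element of $\pi_1S$ representing it. The upper half-plane is denoted $\HH$.

\subsection{Representations}

Let $\X(S)$ be the space of conjugacy classes of nonelementary representations $\pi_1S\to\PSL_2\CC$ sending peripheral elements to parabolics. The discrete faithful ones form a closed subset $\AH(S)$ \cite{jorgensen}. For a curve $c$ put $t_c(\rho)=\tr^2\rho(c)$, and for a set of curves $Q$ put $t_Q=(t_c)_{c\in Q}$.

We say that $\rho$ \textbf{has top} $X\in\T(S)$ if the universal cover of $X$ has a $\rho$--equivariant conformal embedding in $\hat\CC$. By Bers \cite{bers}, such a $\rho$ lies in $\AH(S)$, the translation length of $\rho(c)$ is at most twice the length of $c$ in $X$, and the pairs $(X,\rho)$ with $X$ in a given compact set form a compact set. We also need the following form of Bers' inequality.

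\begin{lemma}\label{annulus}
Suppose $\rho$ has top $X$, that $X$ contains an annulus of modulus $a$ with core $c$, and that $\rho(c)$ is loxodromic. Then $\rho(c)$ is conjugate to $z\mapsto e^{2\pi i/w}z$ for some $w$ with $\im w\geq a$.
\end{lemma}
\begin{proof}
The annulus embeds in the torus $\CC^*/\langle\rho(c)\rangle$. For a suitable logarithm $2\pi i/w$ of the multiplier, this torus is $\CC/(\ZZ+w\ZZ)$ and the core lies in the class $1$. An annulus in this class has modulus at most $\im w$.
\end{proof}

\subsection{Twisting}

Let $A\neq1$ be a M\"obius transformation with $|\tr^2A-4|<1$. Its lift with trace near $2$ has a principal logarithm, and we put $A^s=\exp(s\log A)$ for $s\in\CC$. This is holomorphic in $(A,s)$. If $A$ is not parabolic, write the eigenvalues of $\log A$ as $\pm\pi i/w$ and call $w$ the \textbf{period} of $A$. Then $A^s=1$ if and only if $s\in w\ZZ$, and
\begin{equation}\label{E:h}
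\tr^2A=h(w):=4\cos^2(\pi/w),\qquad h'(w)\sim 8\pi^2/w^3\quad (w\to\infty).
\end{equation}
The period is defined up to sign, and it tends to infinity as $A$ tends to a parabolic. For loxodromic $A$ we take $\im w>0$.

A pants decomposition $Q$ presents $\pi_1S$ as a graph of groups. Given a representation $\rho$ and, for each $q\in Q$, an element $A_q$ commuting with $\rho(q)$, we may \textbf{reglue} $\rho$ along $q$ by $A_q$. If $H$ and $H'$ are the two pants subgroups adjacent along the element $q$, the result is conjugate to a representation equal to $\rho$ on $H$ and to $A_q\rho A_q^{-1}$ on $H'$. Regluing is continuous in all the data.

We write $\rho*s$ for the regluing by the elements $\rho(q)^{s_q}$. For $s\in\ZZ^Q$ this is precomposition with a product of Dehn twists, so it is defined for all $\rho$ and preserves $\AH(S)$. When each $\rho(q)$ is nearly parabolic it is defined for all $s\in\CC^Q$, and it is unchanged by adding the period of $\rho(q)$ to $s_q$.

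\begin{lemma}\label{bounded}
Suppose the representations $\rho_k$ converge to a point of $\AH(S)$, and that their regluings by elements $A_{k,q}$ converge, up to conjugacy, to a point of $\AH(S)$. Then the $A_{k,q}$ are bounded.
\end{lemma}
\begin{proof}
Normalize the regluings as above, and let $g_k$ conjugate them to a convergent sequence. Conjugation acts properly on nonelementary representations. Restricting to $H$ shows that $g_k$ is bounded, and restricting to $H'$ shows that $g_kA_{k,q}$ is bounded.
\end{proof}

\subsection{Maskit coordinates}

For a column vector $v\neq0$ let $A_v$ be the parabolic $u\mapsto u+4\det(u,v)\,v$. Then $gA_vg^{-1}=A_{gv}$ for $g\in\SL_2\CC$, and
\begin{equation}\label{E:trace}
\tr(A_u^{-1}A_v^{\pm1})=2\pm16\det(u,v)^2 .
\end{equation}
Write $[a]$ for the vector $(a,1)^T$. The product $A_{[a+1/2]}A_{[a]}$ is the translation $z\mapsto z+1$. The two factors generate a thrice-punctured sphere group $\Pi_a$ preserving the line $\RR+a$, and every such group having $z\mapsto z+1$ as a boundary element is some $\Pi_a$.

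Let $\PP_Q\subset\X(S)$ consist of the representations taking every pants subgroup of $Q$ isomorphically to a thrice-punctured sphere group, with parabolic boundary. It contains every point of $\AH(S)$ in which the curves of $Q$ are parabolic. Twisting is a simply transitive action of $\CC^Q$ on $\PP_Q$. If we normalize so that $\rho(q)$ is $z\mapsto z+1$, the two adjacent pants groups are $\Pi_a$ and $\Pi_b$ for some $a,b$, and twisting along $q$ translates $b-a$.

Choose a base point at which $b=a$ for every $q$, and let $\sigma_\nu$ be its twist by $\nu\in\CC^Q$. This identifies $\PP_Q$ with $\CC^Q$, so that $\sigma_\nu*s=\sigma_{\nu+s}$. The complex conjugate of $\sigma_\nu$ is $\sigma_{\bar\nu}$. Let $\F_Q\subset\CC^Q$ be the closed set of discrete faithful parameters.

\begin{theorem}[Maskit \cite{maskit}, Kra \cite{kra}]\label{maskit}
For each $X\in\T(S)$, exactly one point of $\PP_Q$ has top $X$. With suitable directions for the twists, this defines a biholomorphism from $\T(S)$ onto an open set $\M_Q\subset\HH^Q$. There is a constant $y_0$ such that $\M_Q$ contains every $\nu$ with all $\im\nu_q>y_0$, and the corresponding surface then contains an annulus of modulus $\im\nu_q-y_0$ with core $q$.
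\end{theorem}

We write $X_Q:\M_Q\to\T(S)$ for the inverse map. If $n\in\ZZ^Q$ and $\rho$ has top $X_Q(\nu+n)$, then $\rho*(-n)$ has top $X_Q(\nu)$.

\begin{lemma}\label{real}
If some coordinate of $\nu$ is real, then $\nu\notin\F_Q$.
\end{lemma}
\begin{proof}
In this case two adjacent pants subgroups $H,H'$ map into one conjugate of $\PSL_2\RR$, in which the image of $H$ is a lattice. If $\sigma_\nu$ is discrete, this lattice has finite index in the image of $\langle H,H'\rangle$. But $H$ has infinite index in $\langle H,H'\rangle$.
\end{proof}

\subsection{Slices and maximal cusps}

A \textbf{slice} is one of the following holomorphic maps $\Theta:\T(S)\to\AH(S)$. For a Bers slice, $\Theta(X)$ is the point of $B_Y$ with top $X$. For the Maskit slice of a pants decomposition $P$, it is the point of $\M_P$ with top $X$. We write $\overline\Theta$ for the closure of the image. Every pants decomposition $Q$ is \textbf{admissible} for a Bers slice. For the Maskit slice of $P$, we call $Q$ admissible if it has no curve in common with $P$.

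\begin{proposition}\label{cusp}
Let $Q$ be admissible for $\Theta$.
\begin{enumerate}
\item The points of $\overline\Theta$ at which the curves of $Q$ have translation length at most a given constant form a compact set.
\item Exactly one point $\rho_Q\in\overline\Theta$ makes all curves of $Q$ parabolic. In the Maskit case it is the only such point of $\F_P\cap\HH^P$.
\item The map $t_Q$ is injective on a neighborhood of $\rho_Q$ in $\overline\Theta$. In the Maskit case it is a holomorphic chart for $\CC^P$ at $\rho_Q$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) A Bers compactification is compact. In the Maskit case $P\cup Q$ fills $S$, so this is Thurston's Double Limit Theorem \cite[Theorem 6.3]{thurston2}.

(2) For existence, pinch $Q$ on $X$ and use (1). Uniqueness in the Bers case is Theorem \ref{maskit} for $\bar S$. In the Maskit case, Keen, Maskit and Series \cite{KMS} show that a discrete faithful representation making $P\cup Q$ parabolic is geometrically finite and is unique up to conjugacy and complex conjugation. By Lemma \ref{real}, $\overline\Theta\subset\HH^P$.

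(3) Consider the Maskit case first. An infinitesimal deformation of a maximal cusp that keeps all cusps parabolic to first order is trivial; see \cite[Chapter 8]{kapovich} or \cite{CS}. By \eqref{E:trace}, a nonzero tangent vector to $\CC^P$ at $\rho_Q$ changes some trace, so it is not trivial. Hence $dt_Q$ is invertible at $\rho_Q$.

In the Bers case, recall that holonomy is a local biholomorphism from marked projective structures on $\bar S$ to $\X(S)$ \cite{hejhal,luo}. Taking the underlying complex structure gives a holomorphic map $\kappa$ from a neighborhood of $\rho_Q$ to $\T(\bar S)$, equal to $Y$ on $\overline{B_Y}$. On $\PP_Q$ it inverts the Maskit embedding for $\bar S$, so $s\mapsto\kappa(\rho_Q*s)$ has invertible derivative at $0$. Therefore $s\mapsto\kappa(\rho*s)$ is injective on a fixed ball about $0$ for all $\rho$ near $\rho_Q$. Two representations near $\rho_Q$ with the same $t_Q$ are conjugate on each pair of pants, and so differ by a small twist. If both lie in $\overline{B_Y}$, that twist is zero.
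\end{proof}

\subsection{Some traces}

We need two computations, of a kind familiar from \cite{kra,KS}. For a four-punctured sphere write the fundamental group as $\langle g_1,\dots,g_4\mid g_1g_2g_3g_4\rangle$ and let $c=g_1g_2$. The points of $\PP_{\{c\}}$ are
\begin{equation}\label{E:four}
g_1=A_{[x]}^{-1},\qquad g_2=A_{[x+1/2]}^{-1},\qquad g_3=A_{[1/2]},\qquad g_4=A_{[0]} .
\end{equation}
Here $x$ is the Maskit coordinate, up to sign and a real constant.

\begin{lemma}\label{phase}
On the four-punctured sphere there are curves $q,q'\neq c$, differing by a Dehn twist, with the following property. If $x$ and $x'$ are discrete faithful parameters making $q$ and $q'$ parabolic, respectively, then $\frac{dt_q}{dx}(x)$ is imaginary and nonzero, while $\frac{dt_{q'}}{dx}(x')$ is not imaginary.
\end{lemma}
\begin{proof}
Let $q=g_1g_3$ and $q'=g_1(g_2g_3)^{-1}g_3(g_2g_3)$. These differ by a twist about $g_2g_3$. We have
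\[ (g_2g_3)^{-1}[1/2]=(1+16x^2)[1/2]-4x[x+1/2]. \]
With $z=4x$, equation \eqref{E:trace} therefore gives
\[ \tr q=2+(z-2)^2,\qquad \tr q'=2+f(z)^2,\qquad f(z)=z^3-2z^2+3z-2 . \]
If either trace were $+2$, the two parabolic factors would share a fixed point and commute. So at the parameters in question $z-2=\pm2i$ and $f(z)=\pm2i$, respectively. The two derivatives are then $\pm64i$ and $\pm64i\,f'(z)$.

Put $u=z-2/3$, so that $f=u^3+\frac53u-\frac{16}{27}$ and $f'=3u^2+\frac53$. If $f'$ is real, then $u$ is real or imaginary, so $f$ is real or has real part $-16/27$. Neither is possible when $f=\pm2i$.
\end{proof}

\begin{lemma}\label{product}
Let $\{c_1,c_2\}$ be a pants decomposition of a five-punctured sphere, or a decomposition of a twice-punctured torus by nonseparating curves. There are disjoint curves $q_1,q_2$, with $q_1$ crossing $c_1$ but not $c_2$ and with $q_2$ crossing $c_2$, such that
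\[ t_{q_1}=f_1(x),\qquad t_{q_2}=f_2(xy) \]
for polynomials $f_1,f_2$. Here $x$ and $y$ are the Maskit coordinates of $c_1$ and $c_2$, up to signs and real constants.
\end{lemma}
\begin{proof}
Start from \eqref{E:four}, with $c_1=g_1g_2$, $c_2=g_4$ and $q_1=g_2g_3$. Then $\tr q_1=2+16x^2$.

For the sphere, let $j=\left(\begin{smallmatrix}0&-1/2\\2&0\end{smallmatrix}\right)$ and factor $g_4=g_5g_6$, where
\[ g_5=jA_{[y-1/2]}^{-1}j^{-1},\qquad g_6=jA_{[y]}^{-1}j^{-1}. \]
Take $q_2=g_6g_1$. By \eqref{E:trace}, $\tr q_2=2-4(4xy+1)^2$.

For the torus, adjoin a stable letter $e$ with $eg_1e^{-1}=g_4^{-1}$, namely
\[ e=\begin{pmatrix}1&0\\-4y&1\end{pmatrix}\begin{pmatrix}1&-x\\0&1\end{pmatrix}. \]
Take $q_2=e$. It lies in the one-holed torus bounded by $q_1=g_1^{-1}eg_1e^{-1}$, and $\tr q_2=2+4xy$.

In both cases the twists along $c_1$ and $c_2$ translate $x$ and $y$.
\end{proof}

\section{Magnifying a maximal cusp}\label{S:magnify}

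Fix a slice $\Theta$ and an admissible $Q$. Since $\rho_Q\in\PP_Q$, we can write $\rho_Q=\sigma_\beta$ with $\beta\in\CC^Q$. For $n\in\ZZ^Q$ define
\[ H_n(\nu)=\big(h(n_q+\nu_q-\beta_q)\big)_{q\in Q}. \]
We say that $n$ is \textbf{large}, or that $n\to\infty$, if this holds for $\min_q|n_q|$. The signs and ratios of the $n_q$ are unrestricted. On any bounded open set, $H_n$ is a holomorphic embedding for large $n$, and it converges to the constant $(4,\dots,4)$. The next theorem says that in the coordinates $H_n^{-1}\circ t_Q$ the slice converges to the Maskit embedding for $Q$.

\begin{theorem}\label{magnify}
Let $K_+\subset\M_Q$ and $K_-\subset\CC^Q-\F_Q$ be compact. For every sufficiently small neighborhood $\N$ of $\rho_Q$ in $\AH(S)$ and all large $n$,
\[ H_n(K_+)\subset t_Q\big(\N\cap\Theta(\T(S))\big)\qquad\text{and}\qquad H_n(K_-)\cap t_Q(\N)=\emptyset . \]
\end{theorem}

\begin{proof}
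Suppose the second assertion fails. Then there are $\rho_k\to\rho_Q$ in $\AH(S)$, $n_k\to\infty$ and $\nu_k\to\nu\in K_-$ with $t_Q(\rho_k)=H_{n_k}(\nu_k)$. The coordinates of $n_k+\nu_k-\beta$ are, up to sign, the periods of the elements $\rho_k(q)$. So
\[ \rho_k*(-n_k)=\rho_k*(\nu_k-\beta)\longrightarrow\sigma_\nu . \]
Since $\AH(S)$ is closed, $\nu\in\F_Q$, a contradiction.

For the first assertion, choose $y$ so large that $y-y_0>10$ and
\begin{equation}\label{E:y}
0<y-\im\beta_q<2(y-y_0)\quad\text{for all }q\in Q.
\end{equation}
Choose a compact connected set $K'\subset\M_Q$ containing a neighborhood of $K_+$ and the point $(iy,\dots,iy)$. For $\nu\in K'$ put $\rho_{n,\nu}=\Theta(X_Q(\nu+n))$.

\begin{claim}
As $n\to\infty$, uniformly on $K'$, we have $\rho_{n,\nu}\to\rho_Q$. Moreover $\rho_{n,\nu}(q)$ is loxodromic, and its period $w_q$ satisfies
\[ l_qw_q-n_q\longrightarrow\nu_q-\beta_q \]
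for suitable integers $l_q=l_q(n,\nu)$.
\end{claim}
\begin{proof}[Proof of claim]
It suffices to find, in any sequence with $n\to\infty$, a subsequence along which this holds. We may assume that $\nu\to\nu_\infty$. The curves of $Q$ have bounded length on $X_Q(\nu+n)$, so by Proposition \ref{cusp}(1) we may assume that $\rho_{n,\nu}$ converges. The representations $\rho_{n,\nu}*(-n)$ have top $X_Q(\nu)$, so we may assume that they converge too. By Lemma \ref{bounded}, the elements $\rho_{n,\nu}(q)^{-n_q}$ are bounded.

It follows that the translation length of $\rho_{n,\nu}(q)$ tends to zero. So $q$ is parabolic in both limits. The first limit is then $\rho_Q=\sigma_\beta$. The second has top $X_Q(\nu_\infty)$, so it is $\sigma_{\nu_\infty}$.

Any limit of $\rho_{n,\nu}(q)^{-n_q}$ commutes with the parabolic $\sigma_\beta(q)$, and so equals $\sigma_\beta(q)^{s_q}$ for some $s_q$. Regluing is continuous, so $\sigma_{\beta+s}=\sigma_{\nu_\infty}$ and $s=\nu_\infty-\beta$. Thus $\rho_{n,\nu}(q)^{n_q+s_q}\to1$. The principal logarithm of this element is small and commutes with $\log\rho_{n,\nu}(q)$, which has a nonzero limit. So the element equals $\rho_{n,\nu}(q)^{\epsilon}$ with $\epsilon\to0$, and
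\[ \rho_{n,\nu}(q)^{n_q+s_q-\epsilon}=1 . \]
Hence $\rho_{n,\nu}(q)$ is not parabolic, and $n_q+s_q-\epsilon$ is an integer multiple of its period.
\end{proof}

The periods $w_q$ tend uniformly to infinity. So for large $n$ the integer $l_q$ is unique and is continuous in $\nu$, hence constant on $K'$. We evaluate it at $\nu=(iy,\dots,iy)$. There $l_q\im w_q\to y-\im\beta_q$, while $\im w_q\geq y-y_0$ by Lemma \ref{annulus} and Theorem \ref{maskit}. By \eqref{E:y}, $l_q=1$.

Consequently $t_Q(\rho_{n,\nu})=H_n(G_n(\nu))$, where $G_n=w-n+\beta$ is holomorphic on the interior of $K'$ and converges uniformly to the identity. For large $n$ the image of $G_n$ contains $K_+$, which completes the proof.
\end{proof}

\section{Realizable maps}\label{S:realize}

From now on $\xi\geq2$. Fix $1\leq m<\xi$, an arbitrary pants decomposition $P_0$, and a subset $C\subset P_0$ of $m$ curves. A \textbf{vertical embedding} is an injective affine map $V:\CC^m\to\CC^{P_0}$ whose coordinates outside $C$ are constant.

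Let $Q$ be any pants decomposition. An entire map $F:\CC^m\to\CC^Q$ is \textbf{realizable} if the following holds. For all compact sets $K_+,K_-\subset\CC^m$ with
\[ F(K_+)\subset\M_Q,\qquad F(K_-)\cap\F_Q=\emptyset, \]
there is a vertical embedding $V$ with
\[ V(K_+)\subset\M_{P_0},\qquad V(K_-)\cap\F_{P_0}=\emptyset . \]
In other words, the pattern that $F$ cuts from the Maskit embedding for $Q$ also appears, to any accuracy, in a coordinate slice for $P_0$. Since $\M_Q$ is open and $\F_Q$ is closed, a locally uniform limit of realizable maps is realizable.

Let $\G_Q$ be the set of $F$ such that $dF+b$ is realizable for every invertible real diagonal matrix $d$ and every $b\in\CC^Q$. This set is closed. It is invariant under translations and under all real diagonal matrices, including singular ones. A homeomorphism of $S$ carrying $Q$ to $Q'$ identifies $\G_Q$ with $\G_{Q'}$. The coordinate inclusion of $\CC^C$ belongs to $\G_{P_0}$.

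Call a pants decomposition $P$ \textbf{loopless} if none of its curves has the same pair of pants on both sides. Such decompositions exist when $\xi\geq2$: change the boundary curve of each one-holed torus by an elementary move. Fix one, with no curve in common with $P_0$, and let $\Gamma$ be the closed semigroup of entire maps $\phi:\CC^P\to\CC^P$ with $\phi\circ\G_P\subset\G_P$. A \textbf{shear} adds to one coordinate an entire function of the others. The goal of this section is the following.

\begin{theorem}\label{shears}
The semigroup $\Gamma$ contains $\SL_\xi(\CC)$ and all shears. The set $\G_P$ contains every injective linear map $\CC^m\to\CC^P$.
\end{theorem}

\subsection{Passing from one Maskit embedding to another}

Let $Q$ and $R$ be pants decompositions with no curve in common. We apply Section \ref{S:magnify} to the Maskit slice of $Q$ at its maximal cusp $\rho_R\in\CC^Q$. Let $J=J(Q,R)$ be the derivative of $t_R$ at $\rho_R$, which is invertible by Proposition \ref{cusp}(3).

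\begin{lemma}\label{pass}
Let $b\in\CC^R$ and let $n_k\to\infty$ in $\ZZ^R$. Let $\mu_k\to\rho_R$ be the points of $\CC^Q$ with $t_R(\mu_k)=H_{n_k}(b)$. Suppose $F_k:\CC^m\to\CC^Q$ are realizable, that $F_k\to\rho_R$, and that for each $r\in R$
\[ \frac{n_{k,r}^3}{8\pi^2}\big(t_r\circ F_k-t_r(\mu_k)\big)\longrightarrow G_r , \]
all locally uniformly. Then $b+G:\CC^m\to\CC^R$ is realizable.
\end{lemma}
\begin{proof}
By \eqref{E:h}, on any compact set we have $t_R\circ F_k=H_{n_k}\circ G_k$ for large $k$, where $G_k\to b+G$ uniformly. Let $K_\pm$ be compact sets as in the definition, for the map $b+G$. For large $k$, the sets $G_k(K_+)$ and $G_k(K_-)$ lie in fixed compact subsets of $\M_R$ and $\CC^R-\F_R$. Since $t_R$ is injective near $\rho_R$, Theorem \ref{magnify} gives $F_k(K_+)\subset\M_Q$ and $F_k(K_-)\cap\F_Q=\emptyset$. Now use that $F_k$ is realizable.
\end{proof}

\begin{lemma}\label{linear}
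$J\,\G_Q\subset\G_R$.
\end{lemma}
\begin{proof}
Let $F\in\G_Q$, and let $d$ and $b$ be given. Choose integers with $n_{k,r}^3/k^3\to d_r$ and put $F_k=\mu_k+8\pi^2k^{-3}F$. Lemma \ref{pass} shows that $b+dJF$ is realizable.
\end{proof}

Order $Q=\{c_1,\dots,c_\xi\}$ and replace its curves one at a time. At the $i$--th step, replace $c_i$ by any other curve $q_i$ for which $\{q_1,\dots,q_i,c_{i+1},\dots,c_\xi\}$ is a pants decomposition. We call the passage from $Q$ to $R=\{q_1,\dots,q_\xi\}$ a \textbf{triangular move}. Since $q_i$ crosses $c_i$, the two decompositions have no common curve. Since $q_i$ is disjoint from $c_j$ for $j>i$, the function $t_{q_i}$ depends only on the first $i$ coordinates. So $J$ is lower triangular. Let $\Delta$ be its diagonal part.

\begin{lemma}\label{triangular}
For a triangular move, $\G_R=\Delta\,\G_Q$.
\end{lemma}
\begin{proof}
Conjugate $J$ by $\diag(\epsilon,\epsilon^2,\dots,\epsilon^\xi)$ and let $\epsilon\to0$. By Lemma \ref{linear}, $\Delta\G_Q\subset\G_R$. Reversing the steps gives a triangular move from $R$ to $Q$, so $\Delta'\G_R\subset\G_Q$ for some invertible diagonal $\Delta'$. Up to a positive diagonal matrix, $\Delta'\Delta$ is unitary, and the positive powers of a unitary matrix accumulate at its inverse. Hence $\Delta'\Delta\G_Q=\G_Q$, and both inclusions are equalities.
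\end{proof}

\subsection{Linear maps}

\begin{proposition}\label{SL}
$\SL_\xi(\CC)\subset\Gamma$.
\end{proposition}
\begin{proof}
We first show that any one coordinate can be multiplied by a nonreal number. Order $P$ so that the given curve is $c_\xi$. For $i<\xi$, let $q_i$ be the image of $c_i$ under a homeomorphism supported in the subsurface of complexity one in which the $i$--th step takes place. Then $\{q_1,\dots,q_{\xi-1},c_\xi\}$ is again loopless, so the last step takes place in a four-holed sphere $W$. Complete the move in two ways, using the curves $q,q'\subset W$ of Lemma \ref{phase}. This gives decompositions $R,R'$ and diagonal matrices $\Delta,\Delta'$. A Dehn twist carries $R$ to $R'$, so Lemma \ref{triangular} gives $\Delta\G_P=\Delta'\G_P$.

The cusps $\rho_R$ and $\rho_{R'}$ have the same first $\xi-1$ coordinates, by Proposition \ref{cusp}(2) applied to the components of $S-c_\xi$. So $\Delta$ and $\Delta'$ agree except in the last entry. At either cusp, $\partial W$ and $c_\xi$ are parabolic, and varying the last coordinate moves the restriction to $\pi_1W$ through the family \eqref{E:four}. So the last entries are, up to sign, the two derivatives in Lemma \ref{phase}. Their ratio $\lambda$ is not real. Thus $\diag(1,\dots,1,\lambda)$ and its inverse lie in $\Gamma$.

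Next let $c_1,c_2\in P$ be distinct curves in the boundary of one pair of pants, taken in either order. Since $P$ is loopless, they span a subsurface as in Lemma \ref{product}. Choose a triangular move beginning with the curves $q_1,q_2$ of that lemma. At the cusp, $x$ and $y$ are nonreal by Lemma \ref{real}. Hence $J_{21}/J_{22}=\pm y/x$ is nonzero.

For real $s\neq0$, conjugate $J$ by $\diag(1,s,\epsilon,\epsilon^2,\dots)$ and let $\epsilon\to0$. By Lemmas \ref{linear} and \ref{triangular}, $\Gamma$ contains the elementary matrix with $(2,1)$ entry $sJ_{21}/J_{22}$. Conjugating by the matrix that multiplies the second coordinate by $\lambda$, and taking products, we obtain this elementary matrix with an arbitrary complex entry. Any two curves of $P$ are joined by a chain of such pairs, so these matrices generate $\SL_\xi(\CC)$.
\end{proof}

\subsection{Shears}

\begin{proposition}\label{quadratic}
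For some $a\neq0$, the map $\Sigma(v)=(v_1,\,v_2+av_1^2,\,v_3,\dots,v_\xi)$ lies in $\Gamma$.
\end{proposition}
\begin{proof}
Use a triangular move $P\to R$ as in the second half of the previous proof. Changing signs and translating do not affect $\G_P$, so we may take the first two coordinates to be $x$ and $y$. Let $x_*,y_*$ be their values at $\rho_R$, and put $a=-y_*/x_*^2$.

Let $F\in\G_P$. By Lemma \ref{triangular}, it suffices to show that $b+d\Delta\Sigma F$ is realizable for every invertible real diagonal $d$ and every $b$. Choose integer vectors $n=n_k\to\infty$ such that the real numbers $\lambda_i=8\pi^2d_i/n_i^3$ satisfy
\[ \lambda_1^2/\lambda_2\to1,\qquad \lambda_j/\lambda_i\to0\quad\text{whenever } i\geq3\text{ and } j<i . \]
For example, take $n_1=k$, take $n_2$ to be the integer part of a suitable real multiple of $k^2$, and take $n_i=\lfloor k^{1/i}\rfloor$ for $i\geq3$. Let $\mu_k$ be as in Lemma \ref{pass}, with first two coordinates $x_k,y_k$, and define
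\[ L_k(v)=\mu_k+\Big(\lambda_1v_1,\ \ \lambda_2v_2-\frac{y_k}{x_k}\lambda_1v_1,\ \ \lambda_3v_3,\ \dots,\ \lambda_\xi v_\xi\Big). \]
The linear part of $L_k$ is a real diagonal matrix followed by an elementary matrix. By Proposition \ref{SL}, $F_k=L_k\circ F$ is realizable.

The $v_1$--axis has been placed tangent to a level set of $xy$. Indeed, at the point $L_k(v)$,
\begin{align*}
xy-x_ky_k&=x_k\lambda_2v_2-\frac{y_k}{x_k}\lambda_1^2v_1^2+\lambda_1\lambda_2v_1v_2\\
&=\lambda_2x_*\big(v_2+av_1^2+o(1)\big).
\end{align*}
Since $t_{q_2}=f_2(xy)$ and $J_{22}=x_*f_2'(x_*y_*)$, this gives
\[ t_{q_2}(L_k(v))-t_{q_2}(\mu_k)=\lambda_2J_{22}\big(v_2+av_1^2+o(1)\big). \]
For $i\neq2$, the function $t_{q_i}$ depends only on the first $i$ coordinates, and those before the $i$--th vary by $o(\lambda_i)$. So
\[ t_{q_i}(L_k(v))-t_{q_i}(\mu_k)=\lambda_iJ_{ii}\big(v_i+o(1)\big). \]
These estimates are locally uniform in $v$. Lemma \ref{pass} now applies with $G=d\Delta\Sigma F$.
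\end{proof}

\begin{proof}[Proof of Theorem \ref{shears}]
We show by induction on $k$ that $\Gamma$ contains every shear $v_2\mapsto v_2+f(v_1)$ with $f$ a polynomial of degree at most $k$. Coordinates after the second are fixed throughout, and we omit them. Conjugation by diagonal matrices in $\SL_2(\CC)$ changes the coefficient of a monomial shear arbitrarily. So the case $k=2$ follows from Propositions \ref{SL} and \ref{quadratic}.

Assume the statement for some $k\geq2$. The map
\[ \psi(v)=v+(v_1-v_2)^2(1,1) \]
is conjugate in $\SL_2(\CC)$ to a quadratic shear, so it lies in $\Gamma$. Near the origin it takes the $v_1$--axis to the graph of
\[ f(u)=u-\tfrac12\big(\sqrt{1+4u}-1\big), \]
whose Taylor coefficients of order two and higher are all nonzero. Follow $\psi$ by the shear that subtracts the degree $k$ Taylor polynomial of $f$. The result $\phi\in\Gamma$ fixes $0$, has identity derivative there, and satisfies
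\[ \phi_2(v_1,0)=a'v_1^{k+1}+O(v_1^{k+2}),\qquad a'\neq0 . \]
As $\epsilon\to0$,
\[ \big(\epsilon^{-1}\phi_1(\epsilon v_1,\epsilon^{k+1}v_2),\ \epsilon^{-k-1}\phi_2(\epsilon v_1,\epsilon^{k+1}v_2)\big)\longrightarrow\big(v_1,\ v_2+a'v_1^{k+1}\big). \]
So this shear lies in $\Gamma$, completing the induction.

Every polynomial is a linear combination of powers of linear forms. Conjugating by $\SL_\xi(\CC)$, composing and taking limits, we obtain all shears.

Finally, Lemma \ref{linear} carries the coordinate inclusion in $\G_{P_0}$ to an injective linear map in $\G_P$. Since $m<\xi$, the group $\SL_\xi(\CC)$ is transitive on such maps.
\end{proof}

\section{The main theorem}\label{S:main}

\subsection{Islands}

We keep $P_0$ and $C$ as above, and now assume $2m\leq\xi$.

\begin{proposition}\label{island}
Let $K$ and $O$ be as in Theorem \ref{main}. There are a bounded open set $E$ with $K\subset E\subset O$ and a vertical embedding $V$ such that
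\[ V(K)\subset\M_{P_0},\qquad V(\partial E)\cap\F_{P_0}=\emptyset . \]
\end{proposition}
\begin{proof}
By Bishop's theorem on special analytic polyhedra \cite{bishop}, there are entire functions $f_1,\dots,f_m$ and a bounded union $E_0$ of components of $\{\max_j|f_j|<1\}$ with $K\subset E_0\subset O$. Replace each $f_j$ by $\frac12f_j^N$ with $N$ large. Then $\max_j|f_j|=1/2$ on $\partial E_0$, and the $f_j$ are as small as we like on $K$.

Write $\CC^P=\CC^m\times\CC^m\times\CC^{\xi-2m}$ and $f=(f_1,\dots,f_m)$, and let $f^2$ denote the coordinatewise square. By Theorem \ref{shears}, each of the maps
\[ (\zeta,0,0),\qquad(\zeta,f(\zeta),0),\qquad(0,f(\zeta),0),\qquad(-f(\zeta)-if(\zeta)^2,\,f(\zeta),\,0) \]
lies in $\G_P$. The second and fourth are obtained from their predecessors by shears, and the third by a singular diagonal matrix. Let $\delta=1/20$. Add $i\delta$ to every coordinate of the last map and multiply by $4y_0/\delta$, where we take $y_0>0$. Call the resulting realizable map $F$.

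For large $N$, every coordinate of $F$ has imaginary part greater than $y_0$ on $K$. So $F(K)\subset\M_P$ by Theorem \ref{maskit}. Define
\[ E=\{\zeta\in E_0\mid F(\zeta)\in\HH^P\}. \]
We check that $\overline E$ misses $\partial E_0$. At a point of $\overline E$, each value $f_j=u+iv$ satisfies
\[ u^2+v^2\leq\tfrac14,\qquad v\geq-\delta,\qquad v-v^2+u^2\leq\delta . \]
These imply $|v|\leq2\delta$, and then $u^2+v^2\leq2\delta+8\delta^2<1/4$, as required.

Therefore at each point of $\partial E$ some coordinate of $F$ is real, and $F(\partial E)\cap\F_P=\emptyset$ by Lemma \ref{real}. Apply the definition of realizability with $K_+=K$ and $K_-=\partial E$.
\end{proof}

\subsection{Repeating an island}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P_0$ be any pants decomposition and let $C\subset P_0$ consist of $m$ curves. Take $E$ and $V$ from Proposition \ref{island}. For $\omega\in\CC^{P_0-C}$ put $V'(\zeta,\omega)=V(\zeta)+(0,\epsilon\omega)$. If $\epsilon>0$ is small, then
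\[ K_+=V'(K\times\overline D)\subset\M_{P_0},\qquad K_-=V'(\partial E\times\overline D)\subset\CC^{P_0}-\F_{P_0}. \]

Apply Theorem \ref{magnify} to the Bers slice at $\rho_{P_0}$. Choose an open neighborhood $\N$ of $\rho_{P_0}$ in $\AH(S)$ as in that theorem, so small that $t_{P_0}$ is injective on the closure of $\N\cap\overline{B_Y}$. Choose a smaller closed neighborhood $\N_1\subset\N$. Let $n$ have all entries equal to $k$ on $C$ and equal to $l$ on $P_0-C$. For all large positive $k$ and $l$,
\begin{equation}\label{E:twosided}
H_n(K_+)\subset t_{P_0}(\N_1\cap B_Y),\qquad H_n(K_-)\cap t_{P_0}(\N)=\emptyset .
\end{equation}
On a neighborhood of $\overline E\times\overline D$, the map $H_n\circ V'$ is an open embedding of product form, say $(\zeta,\omega)\mapsto(\Phi_k(\zeta),\Psi_l(\omega))$. Fix a large $l$ and define
\begin{align*}
\hat U&=\{\rho\in\N\mid t_{P_0-C}(\rho)\in\Psi_l(D)\},\\
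\hat U_k&=\{\rho\in\hat U\mid t_C(\rho)\in\Phi_k(E)\},\\
\chi_k&=(H_n\circ V')^{-1}\circ t_{P_0}:\hat U_k\to E\times D .
\end{align*}
The sets $\hat U$ and $\hat U_k$ are open in $\AH(S)$. By \eqref{E:twosided}, no point of $\hat U$ has $t_C\in\Phi_k(\partial E)$. So $\hat U_k$ is also closed in $\hat U$. The compact sets $\Phi_k(\overline E)$ converge to $(4,\dots,4)$ without containing it, so after passing to a subsequence the $\hat U_k$ are disjoint.

Let $U$ and $U_k$ be the intersections of $\hat U$ and $\hat U_k$ with $\overline{B_Y}$. By the choice of $\N$, the map $\chi_k$ is an embedding on $U_k$. By \eqref{E:twosided}, $\chi_k(U_k\cap B_Y)$ contains $K\times D$.

The sets $U_k\cap\chi_k^{-1}(K\times\{0\})$ lie in the compact set $\N_1\cap\overline{B_Y}$, and their images under $t_{P_0}$ converge to the single point $(4,\dots,4,\Psi_l(0))$. Since $t_{P_0}$ is injective there, these sets converge to a point $\rho_l\in U$. The curves of $C$ are parabolic in $\rho_l$, so $\rho_l\in\partial B_Y$. Thus $\rho_l$ has the required property.

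As $l\to\infty$, injectivity also gives $\rho_l\to\rho_{P_0}$. Since $P_0$ was arbitrary, the points we have found accumulate at every maximal cusp. By McMullen's theorem \cite{mcmullen}, maximal cusps are dense in $\partial B_Y$.
\end{proof}

\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{notlc}]
Take $m=1$ and let $K$ be a point. Every neighborhood of $\rho$ contained in $U$ meets $U_k\cap B_Y$ for all large $k$. So the neighborhood is disconnected, and so is its intersection with $B_Y$.

In $\CC^\xi$, a point of $\overline{B_Y}$ can be moved straight toward $\rho$, within $\overline{B_Y}$, until it first meets $\partial B_Y$. Hence if $\rho$ had arbitrarily small connected neighborhoods in $\partial B_Y$, it would also have them in $\overline{B_Y}$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{retracts} and \ref{groups}]
Let $m=\dim L+1$. Vodovoz and Zaidenberg \cite{VZ} proved that the algebra of continuous complex functions on $L$ has $m$ generators. These embed $L$ as a polynomially convex set $K\subset\CC^m$. Choose a neighborhood $O$ with a retraction $r:O\to K$, and apply the proof of Theorem \ref{main}.

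Define $j_k:K\to U_k$ by $\chi_k(j_k(\zeta))=(\zeta,0)$, and let $\pi$ be the projection to $\CC^m$. Then $j_k\circ r\circ\pi\circ\chi_k$ retracts $\hat U_k$ onto $j_k(K)$. Every neighborhood of $\rho$ in $\hat U$ or in $U$ contains $j_k(K)$ for all large $k$. Use these retractions on $N$ such pieces, and a constant map on the rest. This proves Corollary \ref{retracts}. Corollary \ref{groups} follows by taking $L$ to be a finite connected $2$--complex with fundamental group $G$.
\end{proof}

\section{Acylindrical $3$--manifolds}\label{S:acyl}

The proofs of Theorems \ref{magnify} and \ref{main} use only that $\Theta$ is holomorphic, that $\Theta(X)$ has top $X$, and that Proposition \ref{cusp} holds. We finish by checking these properties in one more setting.

\begin{proof}[Proof of Theorem \ref{acyl}]
Let $S$ be the given boundary component, and choose a pants decomposition $P_1$ of the other nontoral components. By Thurston's hyperbolization theorem and quasiconformal deformation theory (see \cite{kapovich}), the geometrically finite structures on $M$ with cusps along $P_1$ and the tori form a holomorphic family
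\[ \hat\Theta:\T(S)\to\AH(M). \]
The restriction $\Theta(X)$ of $\hat\Theta(X)$ to $\pi_1S$ has top $X$. Let $\mathcal D$ be the closure of the image of $\hat\Theta$. It is connected, and it is compact because $\AH(M)$ is compact \cite{thurston1}.

Let $Q$ be a pants decomposition of $S$. Pinching $Q$ gives a point of $\mathcal D$ in which $Q$ is parabolic. By \cite{KMS}, the only other such point of $\AH(M)$ with $P_1$ parabolic is its complex conjugate. The conjugate lies in a different component of $\AH(M)$, because the marked oriented homeomorphism type is locally constant for acylindrical $M$ \cite{ACM}. So this point of $\mathcal D$ is unique. By the infinitesimal rigidity of maximal cusps used in Proposition \ref{cusp}(3), $t_Q$ is injective near it on $\mathcal D$.

We can now repeat the proof of Theorem \ref{main}, with $\mathcal D$ in place of $\overline{B_Y}$, and with $\hat U$ and $\hat U_k$ replaced by their preimages under the restriction map $\AH(M)\to\AH(S)$. We obtain pieces of an open subset of $\AH(M)$, together with embeddings $j_k:K\to\mathcal D$ whose images converge to a point of that subset. The retractions in the proof of Corollary \ref{retracts} are defined exactly as before. Since $\xi(S)/2-1=(3g-5)/2$, the theorem follows.
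\end{proof}

\end{document}
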